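\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amscd,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\BC}{{\mathbb C}} \nc{\BQ}{{\mathbb Q}} \nc{\BL}{{\mathbb L}}
\nc{\BG}{{\mathbb G}}
\nc{\bB}{{\mathbf B}} \nc{\bD}{{\mathbf D}} \nc{\bR}{{\mathbf R}}
\nc{\bT}{{\mathbf T}} \nc{\bi}{{\mathbf i}}
\nc{\CE}{{\mathcal E}} \nc{\CF}{{\mathcal F}} \nc{\CG}{{\mathcal G}}
\nc{\CL}{{\mathcal L}} \nc{\CM}{{\mathcal M}} \nc{\CN}{{\mathcal N}}
\nc{\CO}{{\mathcal O}} \nc{\CQ}{{\mathcal Q}} \nc{\CS}{{\mathcal S}}
\nc{\CT}{{\mathcal T}}
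\nc{\fp}{{\mathfrak p}} \nc{\fq}{{\mathfrak q}} \nc{\fm}{{\mathfrak m}}
\nc{\sR}{{\mathsf R}} \nc{\sH}{{\mathsf H}}
\nc{\cG}{{\check G}}
\nc{\Bun}{\on{Bun}} \nc{\LS}{\on{LS}} \nc{\Spec}{\on{Spec}}
\nc{\QCoh}{\on{QCoh}} \nc{\IndCoh}{\on{IndCoh}} \nc{\Coh}{\on{Coh}}
\nc{\Dmod}{\on{D-mod}} \nc{\Shv}{\on{Shv}} \nc{\Rep}{\on{Rep}}
\nc{\Hom}{\on{Hom}} \nc{\DR}{\on{DR}} \nc{\RH}{\on{RH}}
\nc{\Poinc}{\on{Poinc}} \nc{\Aut}{\on{Aut}}
\nc{\Nilp}{{\on{Nilp}}} \nc{\Ran}{{\on{Ran}}}
\nc{\Betti}{{\on{Betti}}} \nc{\an}{{\on{an}}}
\nc{\ind}{{\mathbf{ind}}} \nc{\oblv}{{\mathbf{oblv}}}
\nc{\Amod}{A\text{-}\mathrm{mod}}

\begin{document}

\title[Riemann--Hilbert for families of Hecke eigensheaves]
{A Riemann--Hilbert correspondence \\ for families of Hecke eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The de Rham and Betti geometric Langlands functors are known to agree on the
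formal neighborhood of each local system. We show that they agree over
holomorphic families of local systems: the relative de Rham functor is an
equivalence between the two categories of families of Hecke eigensheaves, and it
intertwines the Langlands functors. As an application, we show that Langlands
transforms of constructible D-modules are algebraic for both algebraic structures
on the moduli of local systems.
\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

\ssec{The two Langlands functors}

\sssec{}

Let $X$ be a connected smooth projective curve over $\BC$, and let $G$ be a
connected reductive group with dual group $\cG$. Set
$$\bD:=\Dmod_{\frac12}(\Bun_G),\qquad \bB:=\Shv^\Betti_{\frac12,\Nilp}(\Bun_G),$$
and let $\LS_\cG$ and $\LS_\cG^\Betti$ be the stacks of de Rham and Betti
$\cG$-local systems on $X$. In \cite{GR1}, D.~Gaitsgory and S.~Raskin constructed
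functors
$$\BL_G:\bD\to \IndCoh_\Nilp(\LS_\cG),\qquad
\BL^\Betti_G:\bB\to \IndCoh_\Nilp(\LS^\Betti_\cG),$$
and proved that one is an equivalence if and only if the other is. Both are
equivalences by \cite{GLC}. We refer to this fact as GLC.

\sssec{}

The stacks $\LS_\cG$ and $\LS_\cG^\Betti$ are two different algebraic structures
on one analytic stack. The comparison in \cite{GR1} takes place in the
\emph{restricted} theory of \cite{AGKRRV}, in which the semi-simplification of a
local system is only allowed to move infinitesimally.

\medskip

This suffices to transport the truth of GLC from one side to the other. It does
not say whether the formal comparisons converge, or whether those made at
different points fit together. In this paper we show that they do.

\ssec{The main result}

\sssec{}

Let $\sigma:S\to\LS_\cG$ be a family of local systems, with $S$ an affine scheme
of finite type. Let $K\subset S^\an$ be a semi-analytic Stein compact, and let $A$
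be the ring of functions holomorphic near $K$. The monodromy of $\sigma$ is an
$A$-point $\sigma^\Betti$ of $\LS_\cG^\Betti$. We thus have two categories of
families of Hecke eigensheaves,
$$\bD_\sigma:=\bD\underset{\QCoh(\LS_\cG)}\otimes\Amod,\qquad
\bB_\sigma:=\bB\underset{\QCoh(\LS^\Betti_\cG)}\otimes\Amod.$$

\begin{thm} \label{t:intro}
The de Rham complex with coefficients depending holomorphically on a point of $K$
defines an $A$-linear equivalence
$$\RH_\sigma:\bD_\sigma\overset{\sim}\to\bB_\sigma.$$
It commutes with base change in $(S,K)$, and it intertwines the coarse Langlands
functors.
\end{thm}

There is no assumption on $G$ or on the genus, and the members of the family may
be reducible. When $G$ is semi-simple, the genus is at least $2$ and $\sigma$ is
smooth, we also prove the compatibility with the functors $\BL_G$ and
$\BL_G^\Betti$ themselves (Theorem~\ref{t:indcoh}).

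\sssec{}

Theorem~\ref{t:intro} has global consequences, which formal neighborhoods cannot
detect. Let $G$ be semi-simple and the genus at least $2$. We will prove:

\begin{itemize}

\item If $\CF\in\bD$ is constructible (see Sect.~\ref{sss:constr}), then the
analytifications of the cohomology sheaves of $\BL_G(\CF)$ are also algebraic on
$\LS_\cG^\Betti$ (Theorem~\ref{t:bialg}).

\item For such $\CF$, the Chern character of $\BL_G(\CF)$ on the irreducible locus
lies in the lowest weight part of the cohomology of the Betti stack
(Corollary~\ref{c:chern}).

\item The transforms of the $\delta$-functions of the very stable bundles in one
component of $\Bun_G$ are pairwise non-isomorphic, but their cohomology sheaves
are analytically isomorphic (Corollary~\ref{c:Serre}).

\end{itemize}

\ssec{The method}

\sssec{}

A family of Hecke eigensheaves is typically not holonomic as a D-module on
$\Bun_G$. We do not know in advance that it is coherent, holonomic or regular in
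the relative sense either. So the relative Riemann--Hilbert correspondence of
\cite{FMS} does not apply as it stands.

\sssec{}

Instead, we generate both categories by applying Beilinson's projector to
$\delta$-functions, following an idea from \cite[Sect.~16]{AGKRRV}. The projector
is a countable colimit of Hecke functors twisted by local systems. This has two
consequences: it commutes with the relative de Rham functor, and the complexes of
maps between our generators are countably generated over $A$. By Baire's theorem,
a map between such complexes can be tested at $\BC$-points, where the restricted
theory applies.

\ssec{Earlier work, and what is not done here}

\sssec{}

The comparison on formal neighborhoods is due to \cite{AGKRRV} and
\cite[Sect.~4.2]{GR1}, and we use it as an input. The Betti form of the conjecture
is due to D.~Ben-Zvi and D.~Nadler \cite{BZN}.

\medskip

The abelian model for our results is the work of C.~Schnell \cite{Sch}, who
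compares the analytified Fourier--Mukai transform of a holonomic D-module on an
abelian variety with the transform of its de Rham complex.
Corollary~\ref{c:Serre} is a non-abelian form of Serre's example of algebraic line
bundles that are analytically trivial. Playing countable generation against the
uncountability of $\BC$ is an old device, associated with Amitsur and Dixmier.

\medskip

Since \cite{GLC}, the theory has been extended to positive characteristic
\cite{GR2,OAI}, and a quantum Betti functor has been constructed in \cite{Bo}. We
are not aware of an earlier comparison of the de Rham and Betti categories in
analytic families for non-abelian $G$.

\sssec{}

Our theorem strengthens the comparison in \cite{GR1}, but it is a compatibility
between two known equivalences. It is not a new case of the Langlands
correspondence, and it falls short of \cite{GR1} and its sequels in importance. We
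do not treat ramification or derived parameter schemes $S$, and we do not
characterize the analytic sheaves that come from D-modules.

\ssec{Contents}

\sssec{}

In Sect.~\ref{s:DR} we set up the relative de Rham functor. In Sect.~\ref{s:RH} we
construct $\RH_\sigma$ and state Theorem~\ref{t:main}, which says that it is an
equivalence. The proof is in Sect.~\ref{s:proof}, and does not use GLC.

\medskip

In Sect.~\ref{s:L} we compare the Langlands functors, which completes the proof of
Theorem~\ref{t:intro}. The applications are in Sect.~\ref{s:appl}.

\sssec{Notations and conventions}

We follow \cite{GR1}. Categories are cocomplete DG categories, functors and tensor
products are derived, and $\Hom$ is the complex of maps. We write $\Shv(-)$ for
the category of \emph{all} sheaves of $\BC$-vector spaces in the classical
topology. We use right D-modules, so that the analytic de Rham functor $\DR$ takes
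the dualizing D-module to the dualizing sheaf. The half-twist comes from a
$\mu_2$-gerbe and is \'etale-locally trivial; we drop it from the notation.

\section{The relative de Rham functor} \label{s:DR}

In this section we define the de Rham functor with holomorphic parameters, and
list the operations with which it commutes.

\ssec{Test pairs}

\sssec{} \label{sss:test}

A \emph{test pair} $(S,K)$ consists of a classical affine scheme $S$ of finite
type over $\BC$ and a compact semi-analytic subset $K\subset S^\an$ that has a
basis of Stein neighborhoods. A morphism $(S,K)\to(S',K')$ is a map $S\to S'$ that
takes $K$ into $K'$. We always write
$$A:=\Gamma(K,\CO_{S^\an}),\qquad A':=\Gamma(K',\CO_{(S')^\an}).$$

The ring $A$ is Noetherian by \cite{Fr}. By Cartan's Theorems A and B, its maximal
ideals are the ideals $\fm_x$ of the points $x\in K$, and the maps
$A\to\CO_{S^\an,x}$ are flat. We write $\BC_x:=A/\fm_x$.

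\sssec{} \label{sss:enlarge}

For every test pair $(S,K)$ there is a test pair $(S,K')$ such that $K$ lies in
the interior of $K'$. Indeed, embed a Stein neighborhood of $K$ as a closed
subspace of some $\BC^N$, and intersect it with a large closed ball.

\ssec{Definition and properties}

\sssec{}

Set $\Dmod_A(Y):=\Dmod(Y)\otimes\Amod$ and $\Shv_A(Y):=\Shv(Y)\otimes\Amod$.

\medskip

Let $Y$ be a smooth variety, and let $q:Y^\an\times K\to Y^\an$ be the projection.
Set
$$\CO_{Y,K}:=q_*\bigl(\CO_{(Y\times S)^\an}|_{Y^\an\times K}\bigr).$$
There are no higher direct images, since the fibers of $q$ are Stein compacts.
This is a sheaf of $A$-algebras with an $A$-linear left action of $D_Y$. We define
$$\DR_A:\Dmod_A(Y)\to\Shv_A(Y),\qquad
\DR_A(\CM):=\CM\underset{D_Y\otimes A}\otimes\CO_{Y,K},$$
where $\CM$ and $D_Y$ have been pulled back to $Y^\an$ as sheaves. This functor is
$A$-linear and preserves colimits. For $S=K=\on{pt}$ it is $\DR$.

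\sssec{}

By an \emph{$S$-family of connections} on $Y$ we mean a vector bundle $\CE$ on
$Y\times S$ with a flat connection along $Y$. Let $\CE^\nabla$ be the sheaf of
horizontal sections of $\CO_{Y,K}\otimes_{\CO_Y\otimes\CO(S)}\CE$.

\medskip

If $\Delta\subset Y^\an$ is a polydisc, then $\CE^\an|_{\Delta\times S^\an}$ is,
with its connection, pulled back from $S^\an$; see \cite[I.2.23]{De}. Hence
$\CE^\nabla$ is a local system of finite projective $A$-modules, and
\begin{equation} \label{e:Frob}
\CO_{Y,K}\underset{A}\otimes\CE^\nabla\simeq
\CO_{Y,K}\underset{\CO_Y\otimes\CO(S)}\otimes\CE.
\end{equation}

\begin{prop} \label{p:DR}
For every $\CM\in\Dmod_A(Y)$ there are canonical isomorphisms:

\smallskip

\noindent{\em(a)} $\DR_A(f_*\CM)\simeq f_*\DR_A(\CM)$, for $f:Y\to Z$ proper;

\smallskip

\noindent{\em(b)} $\DR_A(f^!\CM)\simeq f^!\DR_A(\CM)$, for $f:Z\to Y$ smooth;

\smallskip

\noindent{\em(c)} $\DR_A(\CM)\boxtimes\DR(\CN)\simeq\DR_A(\CM\boxtimes\CN)$, for
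$\CN\in\Dmod(Z)$ holonomic;

\smallskip

\noindent{\em(d)} $\DR_A(\CM)\otimes_A\CE^\nabla\simeq\DR_A(\CM\otimes\CE)$, for
$\CE$ an $S$-family of connections on $Y$.

\smallskip

\noindent Here $Z$ is a smooth variety, and $\CM\otimes\CE$ is formed over
$\CO_Y\otimes\CO(S)$.
\end{prop}

\begin{proof}

Point (d) follows from \eqref{e:Frob}.

\medskip

In (a)--(c), the comparison morphisms are given by the same formulas as for $\DR$,
using pullback and multiplication of sections of the sheaves $\CO_{-,K}$. Both
sides preserve colimits in $\CM$. So we may assume that $\CM=\CF\otimes A$, with
$\CF$ a coherent D-module.

\medskip

Embed $S$ into an affine space $T$, and set $\CQ:=\CO_S\otimes_{\CO_T}D_T$. This
is a coherent D-module on $T$, and by the definition of $\DR_A$,
$$\DR_A(\CF\otimes A)\simeq q_*\bigl(\DR(\CF\boxtimes\CQ)|_{Y^\an\times K}\bigr).$$
On coherent D-modules, $\DR$ commutes with proper direct images, with smooth
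inverse images, and with external products by holonomic D-modules; see
\cite[Sect.~4.7]{HTT}. We apply this to $\CF\boxtimes\CQ$. The operation
$q_*((-)|_{Y^\an\times K})$ commutes with the same three operations, by proper
base change and the projection formula.

\end{proof}

\sssec{} \label{sss:stacks}

By (a), applied to closed embeddings, $\DR_A$ extends to singular schemes. By (b)
and smooth descent, it extends to algebraic stacks locally of finite type.

\medskip

The morphisms in Proposition~\ref{p:DR} all come from maps of sheaves of rings, so
they are compatible with composition, base change and products, exactly as for
$\DR$. In other words, $\DR_A$ is a lax symmetric monoidal transformation of sheaf
theories, where we retain only the proper direct images and the smooth inverse
images.

\sssec{}

We call a D-module on a stack \emph{ind-holonomic} if its pullback to each smooth
affine chart is a colimit of holonomic complexes. No regularity is required. For
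such $\CF$, point (c) gives
\begin{equation} \label{e:hol}
\DR_A(\CF\otimes A)\simeq\DR(\CF)\otimes A.
\end{equation}

\sssec{}

A morphism $(S,K)\to(S',K')$ gives maps $\CO_{Y,K'}\to\CO_{Y,K}$, and hence a
natural transformation
\begin{equation} \label{e:bc}
\DR_{A'}(\CM)\underset{A'}\otimes A\to\DR_A(\CM\underset{A'}\otimes A),
\end{equation}
compatible with all of the above. It is not an isomorphism for general $\CM$.

\section{Construction of the Riemann--Hilbert functor} \label{s:RH}

In this section we describe families of eigensheaves as modules over an algebra of
Hecke functors, and show that $\DR_A$ respects this description.

\ssec{Results that we use} \label{ss:input}

\sssec{}

The Hecke functors give rise to an action of $\QCoh(\LS_\cG)$ on $\bD$ by
\cite[Corollary~4.5.5]{Ga}, and to an action of $\QCoh(\LS^\Betti_\cG)$ on $\bB$
by \cite{NY} and \cite[Theorem~18.1.4]{AGKRRV}.

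\sssec{} \label{sss:input}

For $y\in\Bun_G(\BC)$ let $i_y:\on{pt}\to\Bun_G$ be the corresponding map, and set
$\delta_y:=(i_y)_!(\BC)$ in either sheaf theory. The D-module $\delta_y$ is regular
holonomic, and $\DR$ takes it to the sheaf $\delta_y$. It is compact in $\bD$,
since it corepresents $i_y^!$. We will use three facts.

\smallskip

\noindent(A) The embedding $\bi:\bB\to\Shv(\Bun_G)$ has a left adjoint $\bi^L$, and
the objects $\bi^L(\delta_y)$ are compact generators of $\bB$
\cite[Sect.~18.2.6 and Proposition~G.3.5]{AGKRRV}.

\smallskip

\noindent(B) Over any algebraically closed field of characteristic $0$, the
D-module underlying a Hecke eigensheaf has singular support in the conic
Lagrangian $\Nilp$ \cite[Corollary~14.4.10]{AGKRRV}.

\smallskip

\noindent(C) Let $\bD_\Nilp\subset\bD$ consist of the D-modules with singular
support in $\Nilp$. Then $\DR$ restricts to a fully faithful functor
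$\bD_\Nilp\to\bB$. Its image is the restricted part of $\bB$, which contains the
sheaf underlying any Hecke eigensheaf whose eigenvalue is a $\BC$-point. See
\cite[Corollary~16.5.6, Proposition~18.3.2, Theorem~18.3.6]{AGKRRV} and
\cite[Sects.~3.5 and 4.2]{GR1}.

\ssec{Families of eigensheaves}

\sssec{}

A \emph{chart} is a test pair $(S,K)$ together with a map $\sigma:S\to\LS_\cG$. We
use the same letter for the composite $\Spec(A)\to\LS_\cG$. A morphism of charts is
a morphism of test pairs over $\LS_\cG$.

\medskip

Each finite-dimensional representation $V$ of $\cG$ gives an $S$-family of
connections $V_\sigma$ on $X$. The functor $V\mapsto V_\sigma^\nabla$ is exact and
symmetric monoidal, so it defines a map
$$\sigma^\Betti:\Spec(A)\to\LS_\cG^\Betti.$$
The categories $\bD_\sigma$ and $\bB_\sigma$ are defined as in the Introduction.

\sssec{}

There are adjoint pairs
$$\ind_\sigma:\bD\rightleftarrows\bD_\sigma:\oblv,\qquad
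\ind^\Betti_\sigma:\Shv(\Bun_G)\rightleftarrows\bB_\sigma:\oblv,$$
whose right adjoints are conservative and preserve colimits. The functor
$\ind_\sigma$ is base change along $\sigma$. The functor $\ind_\sigma^\Betti$ is
$\bi^L$ followed by base change along $\sigma^\Betti$.

\sssec{}

We now recall Beilinson's projector; see \cite[Sects.~11, 12, 15 and 18.2]{AGKRRV}.
Consider the symmetric monoidal category
\begin{equation} \label{e:Ran}
\Rep(\cG)_{\Ran,A}:=\underset{I\to J}{\on{colim}}\
\Rep(\cG)^{\otimes I}\otimes\Dmod_A(X^J).
\end{equation}
The colimit is over the twisted arrow category of finite sets. The transition
functors are tensor products of representations and direct images along the maps
between powers of $X$. The monoidal structure is the external product.

\medskip

This category acts on $\Dmod_A(\Bun_G)$. Namely, $V\otimes\CT$ acts by applying the
Hecke functor $\sH_V$, which takes values in $\Dmod_A(\Bun_G\times X^J)$, tensoring
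by $\CT$, and integrating over $X^J$. We denote the action by $\star$. Replacing
$\Dmod_A$ by $\Shv_A$, we obtain a category $\Rep(\cG)^\Betti_{\Ran,A}$ that acts
on $\Shv_A(\Bun_G)$.

\sssec{}

Twisting the regular representation by $\sigma$ gives a commutative algebra on $X$,
$$\CO_{\cG,\sigma}:=\bigoplus_{V\in\on{Irr}(\cG)}V\otimes(V^*)_\sigma.$$
Its factorization homology is the commutative algebra
\begin{equation} \label{e:R}
\sR_\sigma:=\underset{\psi:I\to J}{\on{colim}}\
\Bigl(\underset{j\in J}\boxtimes\,
\CO_{\cG,\sigma}^{\otimes\psi^{-1}(j)}\Bigr)\otimes\omega_{X^J}
\ \in\ \Rep(\cG)_{\Ran,A}.
\end{equation}
The same formula, with $(V^*)_\sigma^\nabla$ in place of $(V^*)_\sigma$, defines an
algebra $\sR_\sigma^\Betti\in\Rep(\cG)^\Betti_{\Ran,A}$.

\sssec{} \label{sss:modules}

The property of the projector that we need is that
\begin{equation} \label{e:modules}
\bD_\sigma\simeq\sR_\sigma\text{-mod}(\Dmod_A(\Bun_G)),\qquad
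\bB_\sigma\simeq\sR^\Betti_\sigma\text{-mod}(\Shv_A(\Bun_G)),
\end{equation}
compatibly with the forgetful functors.

\medskip

Let us recall why this holds. The factorization homology of a commutative algebra
represents horizontal sections of its spectrum \cite[Sect.~4.6]{BD2}. So the image
of $\sR_\sigma$ in $\QCoh(\LS_\cG\times\Spec(A))$ is the direct image of the
structure sheaf along the graph of $\sigma$, which is an affine morphism. This
gives the first equivalence. It also gives the second one with $\bB\otimes\Amod$ in
place of $\Shv_A(\Bun_G)$. Finally, an $\sR_\sigma^\Betti$-module in
$\Shv_A(\Bun_G)$ has the Hecke eigen-property, so its Hecke transforms are locally
constant along $X$. It therefore has nilpotent singular support by
\cite[Theorem~18.1.6]{AGKRRV}.

\ssec{Compatibility with the Hecke action}

In this subsection we show that $\DR_A$ commutes with those Hecke functors that
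occur in \eqref{e:R}.

\sssec{}

Let $\bT(X^J)\subset\Dmod_A(X^J)$ be the full subcategory generated by the objects
$$f_*(\omega_{X^{J'}}\otimes\CE)\underset{\CO(S)}\otimes A,$$
where $f:X^{J'}\to X^J$ comes from a map $J\to J'$, and $\CE$ is an $S$-family of
connections on $X^{J'}$. These subcategories are stable under the transition
functors in \eqref{e:Ran} and under external products. So we obtain a symmetric
monoidal category
$$\bR:=\underset{I\to J}{\on{colim}}\ \Rep(\cG)^{\otimes I}\otimes\bT(X^J),$$
which maps to $\Rep(\cG)_{\Ran,A}$. Formula \eqref{e:R} defines $\sR_\sigma$ as an
algebra in $\bR$.

\begin{prop} \label{p:Hecke}
The functor $\DR_A$ induces a symmetric monoidal functor
$\bR\to\Rep(\cG)^\Betti_{\Ran,A}$, which takes the algebra $\sR_\sigma$ to
$\sR_\sigma^\Betti$. For the resulting action of $\bR$ on $\Shv_A(\Bun_G)$, the
functor
$$\DR_A:\Dmod_A(\Bun_G)\to\Shv_A(\Bun_G)$$
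is $\bR$-linear.
\end{prop}

\begin{proof}

Let us say that $\CS\in\Dmod_A(Z)$ is a \emph{K\"unneth object} if the map
$$\DR_A(\CM)\underset{A}\boxtimes\DR_A(\CS)\to\DR_A(\CM\underset{A}\boxtimes\CS)$$
is an isomorphism for all $Y$ and all $\CM\in\Dmod_A(Y)$. By
Proposition~\ref{p:DR}(c,d), a holonomic D-module twisted by an $S$-family of
connections is a K\"unneth object. The class of K\"unneth objects is stable under
colimits, and by Proposition~\ref{p:DR}(a) it is stable under proper direct
images.

\medskip

In particular, all objects of $\bT(X^J)$ are K\"unneth objects. Hence $\DR_A$
induces a symmetric monoidal functor on $\bR$. By Proposition~\ref{p:DR}(d), it
takes the diagram \eqref{e:R}, with its multiplication, to the diagram that defines
$\sR_\sigma^\Betti$.

\medskip

Let $\CS_V$ be the Satake D-module on the Beilinson--Drinfeld Grassmannian over
$X^J$ attached to a finite-dimensional $V$. These D-modules are regular holonomic,
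so the usual Riemann--Hilbert correspondence identifies them, together with their
fusion and convolution, with the Betti Satake sheaves. The object $V\otimes\CT$ of
$\bR$ acts by convolution with the kernel $\CS_V\otimes\CT$.

\medskip

If $\CT$ is a generator of $\bT(X^J)$, then by the projection formula this kernel
is the proper direct image of a Satake D-module over $X^{J'}$ twisted by $\CE$. So
it is a K\"unneth object, and by Proposition~\ref{p:DR}(a,c,d) the functor $\DR_A$
takes it to the Betti kernel of $V\otimes\DR_A(\CT)$. The same then holds for all
$\CT\in\bT(X^J)$.

\medskip

Convolution with a kernel consists of an external product, a smooth pullback,
descent along a smooth map, and a proper direct image. The convolution of two
kernels, and the associativity constraints, are built from the same operations. By
Sect.~\ref{sss:stacks}, the functor $\DR_A$ is therefore lax compatible with
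convolution. The structure maps are isomorphisms when the kernel is a K\"unneth
object, which proves the last assertion.

\end{proof}

\ssec{Statement of the main result}

\sssec{}

By Proposition~\ref{p:Hecke} and \eqref{e:modules}, the functor $\DR_A$ lifts to a
colimit-preserving $A$-linear functor
$$\RH_\sigma:\bD_\sigma\to\bB_\sigma,$$
which takes free modules to free modules. By \eqref{e:hol}, we obtain
\begin{equation} \label{e:RH ind}
\RH_\sigma(\ind_\sigma(\CF))\simeq\ind_\sigma^\Betti(\DR(\CF))
\quad\text{for ind-holonomic }\CF\in\bD.
\end{equation}

For a morphism of charts $(S,K,\sigma)\to(S',K',\sigma')$, the map \eqref{e:bc}
lifts to a natural transformation
\begin{equation} \label{e:RH bc}
\RH_{\sigma'}(\CM)\underset{A'}\otimes A\to\RH_\sigma(\CM\underset{A'}\otimes A),
\qquad\CM\in\bD_{\sigma'}.
\end{equation}

\begin{thm} \label{t:main}
For every chart, the functor $\RH_\sigma$ is an equivalence. For every morphism of
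charts, the map \eqref{e:RH bc} is an isomorphism.
\end{thm}

The proof occupies Sect.~\ref{s:proof}. By adjunction and \eqref{e:RH ind}, the
theorem implies that families of eigensheaves have regular singularities in the
following sense.

\begin{cor} \label{c:reg}
Let $\CM\in\bD_\sigma$, and let $\CF\in\bD$ be ind-holonomic. Then
$$\Hom_{\bD}(\CF,\oblv(\CM))\simeq
\Hom_{\Shv(\Bun_G)}(\DR(\CF),\oblv(\RH_\sigma(\CM))).$$
In particular, the algebraic $!$-fibers of $\CM$ agree with the topological
$!$-fibers of $\DR_A(\CM)$.
\end{cor}

\section{Proof of Theorem \ref{t:main}} \label{s:proof}

In this section we show that $\RH_\sigma$ matches compact generators and the
complexes of maps between them.

\ssec{Reduction steps}

We first deduce the theorem from three propositions, which are proved in the
subsections that follow.

\begin{prop} \label{p:gen}
The objects $\ind_\sigma(\delta_y)$, $y\in\Bun_G(\BC)$, are compact generators of
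$\bD_\sigma$. The objects $\ind_\sigma^\Betti(\delta_y)$ are compact generators of
$\bB_\sigma$.
\end{prop}

\sssec{}

We call a complex over a Noetherian ring \emph{countable} if its total cohomology
is a countably generated module. Submodules of countably generated modules are
countably generated. So countable complexes are stable under cones, shifts and
countable sums, and hence under colimits indexed by countable categories. A
countable complex has a semi-free resolution with countably many generators, so the
property is also stable under base change.

\begin{prop} \label{p:count}
For $y,z\in\Bun_G(\BC)$, the complexes of $A$-modules
$$\Hom_{\bD_\sigma}(\ind_\sigma(\delta_y),\ind_\sigma(\delta_z))
\quad\text{and}\quad
\Hom_{\bB_\sigma}(\ind^\Betti_\sigma(\delta_y),\ind^\Betti_\sigma(\delta_z))$$
are countable.
\end{prop}

\begin{prop} \label{p:Baire}
Let $(S,K)$ and $(S,K')$ be test pairs, with $K$ in the interior of $K'$. Let $N$
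be a countable complex of $A'$-modules such that $N\otimes_{A'}\BC_x=0$ for all
$x\in K'$. Then $N\otimes_{A'}A=0$.
\end{prop}

\sssec{}

Let us prove Theorem~\ref{t:main}. By \eqref{e:RH ind}, the map \eqref{e:RH bc} is
an isomorphism for $\CM=\ind_{\sigma'}(\delta_y)$. By Proposition~\ref{p:gen}, it is
an isomorphism for all $\CM$. This is the second assertion of the theorem.

\sssec{} \label{sss:point}

Suppose that $S=K=\on{pt}$. By Sect.~\ref{sss:input}(B), the category $\bD_\sigma$
consists of the $\sR_\sigma$-modules in $\bD_\Nilp$. By Sect.~\ref{sss:input}(C),
the category $\bB_\sigma$ consists of the $\sR_\sigma^\Betti$-modules in
$\DR(\bD_\Nilp)$. The functor $\DR$ is an equivalence from $\bD_\Nilp$ onto its
image, and by Proposition~\ref{p:Hecke} it intertwines the two monads. So
$\RH_\sigma$ is an equivalence in this case.

\sssec{}

Let now the chart be arbitrary. By Proposition~\ref{p:gen} and \eqref{e:RH ind},
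the functor $\RH_\sigma$ takes a set of compact generators to a set of compact
generators. It remains to show that the cone $N_\sigma$ of
$$\Hom_{\bD_\sigma}(\ind_\sigma(\delta_y),\ind_\sigma(\delta_z))\to
\Hom_{\bB_\sigma}(\ind^\Betti_\sigma(\delta_y),\ind^\Betti_\sigma(\delta_z))$$
vanishes for all $y,z$.

\medskip

For a morphism of charts we have $N_\sigma\simeq N_{\sigma'}\otimes_{A'}A$. Indeed,
maps out of a compact object commute with base change, and \eqref{e:RH bc} is an
isomorphism.

\medskip

Choose $K'$ as in Sect.~\ref{sss:enlarge}, and let $\sigma'$ be the chart given by
$(S,K')$ and the same map to $\LS_\cG$. The complex $N_{\sigma'}$ is countable by
Proposition~\ref{p:count}. Each $x\in K'$ defines a morphism from a one-point chart
to $\sigma'$, so $N_{\sigma'}\otimes_{A'}\BC_x=0$ by Sect.~\ref{sss:point}. Hence
$N_\sigma=0$ by Proposition~\ref{p:Baire}.

\qed[Theorem~\ref{t:main}]

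\ssec{Proof of Proposition \ref{p:gen}}

The $!$-fibers at $\BC$-points do not detect arbitrary D-modules. They do detect
eigensheaves over a larger field, because the nilpotent cone is defined over $\BC$.

\sssec{}

The forgetful functors $\bD_\sigma\to\bD$ and $\bB_\sigma\to\bB$ are conservative
and preserve colimits. Together with Sect.~\ref{sss:input}(A), this gives the Betti
assertion, and the compactness in the de Rham one.

\medskip

It remains to show that if $\CM\in\bD_\sigma$ satisfies $i_y^!(\CM)=0$ for all
$y\in\Bun_G(\BC)$, then $\CM=0$.

\sssec{}

Since $A$ is Noetherian, its residue fields generate $\Amod$; see \cite{Ne}. So it
is enough to show that $\CM_L:=\CM\otimes_AL$ vanishes whenever $L$ is the algebraic
closure of a residue field of $A$.

\medskip

The object $\CM_L$ is a Hecke eigensheaf for the curve $X_L$. By
Sect.~\ref{sss:input}(B), its singular support lies in $\Nilp_L$. Its $!$-fibers
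vanish at all the $L$-points that come from $\BC$-points.

\sssec{}

Let $Y\to\Bun_G$ be a smooth map from an affine variety over $\BC$, and let
$\Lambda\subset T^*(Y)$ be the conic Lagrangian induced by $\Nilp$. Choose a finite
stratification of $Y$ by smooth connected subvarieties $Y_\alpha$ such that
$\Lambda\subset\bigsqcup_\alpha T^*_{Y_\alpha}(Y)$.

\medskip

We argue by induction on the strata. Suppose that $\CM_L$ vanishes over an open
union of strata $U$, and let $Y_\alpha$ be open in $Y-U$. By Kashiwara's lemma,
over $U\cup Y_\alpha$ the object $\CM_L$ is the direct image of a complex
$\CM_\alpha$ on $(Y_\alpha)_L$, and the singular support of $\CM_\alpha$ lies in the
zero section.

\medskip

Thus each cohomology of $\CM_\alpha$ is a union of vector bundles with connection.
Since $(Y_\alpha)_L$ is connected, the fiber at any point is an exact and faithful
functor on such D-modules. Taking a point that comes from $Y_\alpha(\BC)$, we find
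that $\CM_\alpha=0$.

\qed[Proposition~\ref{p:gen}]

\ssec{Proof of Proposition \ref{p:count}}

By adjunction, the two complexes are $i_y^!(\sR_\sigma\star(\delta_z\otimes A))$ and
$i_y^!(\sR^\Betti_\sigma\star(\delta_z\otimes A))$. We compute them from
\eqref{e:R}.

\sssec{}

For D-modules, $i_y^!$ commutes with colimits and with integration over $X^J$. The
index category in \eqref{e:R} is equivalent to a countable one, and $\on{Irr}(\cG)$
is countable. So the first complex is a countable colimit of countable sums of
complexes of the form
$$\on{C}^\cdot_{\on{dR}}(X^J,\CN\otimes\CE)\underset{\CO(S)}\otimes A,
\qquad\CN=(i_y\times\on{id})^!\,\sH_V(\delta_z).$$
Here $V$ is finite-dimensional and $\CE$ is an $S$-family of connections.

\medskip

The complex $\CN$ is bounded and holonomic. Its cohomologies therefore have
countable-dimensional spaces of sections over affine open sets. Computing with the
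\v Cech--de Rham complex, we see that each of the above terms is countable.

\sssec{}

On the category of all Betti sheaves, $i_y^!$ does not commute with colimits. We
replace it by ordinary stalks, using the following lemma.

\begin{lem} \label{l:stalks}
Let $Y$ be a smooth affine variety, $\Lambda\subset T^*(Y)$ a closed conic algebraic
Lagrangian, and $\CN$ a bounded constructible complex on $Y$. Then the functor
$\Hom(\CN,-)$ on $\Shv_\Lambda(Y)$ is obtained from stalk functors by finitely many
shifts and cones.
\end{lem}

\begin{proof}

There is an algebraic stratification of $Y$ along which $\CN$ and all objects of
$\Shv_\Lambda(Y)$ are locally constant. Refine it to a semi-algebraic triangulation,
which presents $Y$ as a union of open simplices of a finite simplicial complex.
Complexes that are constant on each of these simplices are the same as functors on
the finite poset of the simplices; see \cite[Sects.~8.1--8.4]{KS} for these facts.
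The functor attached to $\CN$ has a finite resolution by representable functors, and
these corepresent the stalks.

\end{proof}

\sssec{}

The sheaf $\sR^\Betti_\sigma\star(\delta_z\otimes A)$ lies in $\bB$. Apply
Lemma~\ref{l:stalks} on a smooth affine chart of $\Bun_G$, with $\CN$ the skyscraper
at a point above $y$. We see that it suffices to show that the ordinary stalks of
this sheaf are countable.

\medskip

Stalks commute with colimits and with proper direct images. So each stalk is a
countable colimit of countable sums of complexes
$\on{C}^\cdot(X^J,\CN\otimes\CE^\nabla)$, with $\CN$ bounded and constructible.
These are perfect complexes over $A$, as one sees from a finite triangulation of
$X^J$.

\qed[Proposition~\ref{p:count}]

\ssec{Proof of Proposition \ref{p:Baire}}

The point is that a countable complex has the same cohomology at the generic point
of a subvariety as at a very general closed point of it.

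\sssec{}

By \cite{Ne} again, it is enough to show that $N\otimes_{A'}\kappa(\fp)=0$ for every
prime $\fp\subset A$. Let $\fp'\subset A'$ be the preimage of $\fp$, and set
$$B:=A'/\fp',\qquad N_B:=N\underset{A'}\otimes B.$$
We will show that $N_B$ vanishes over the field of fractions of $B$.

\sssec{}

Each $H^i(N_B)$ is the union of an increasing sequence of finitely generated
submodules. Each successive quotient becomes free after inverting one non-zero
element of the domain $B$. So there is a countable multiplicative set
$\Sigma\subset A'-\fp'$ such that all the modules $H^i(N_B)[\Sigma^{-1}]$ are free
over $B[\Sigma^{-1}]$.

\medskip

Then $N_B[\Sigma^{-1}]$ is a direct sum of shifts of free modules, and it vanishes
as soon as one of its fibers does. It therefore suffices to find $x\in K'$ at which
all elements of $\fp'$ vanish and no element of $\Sigma$ does.

\sssec{}

Choose $x_0\in K$ with $\fp\subset\fm_{x_0}$. The map
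$A_{\fm_{x_0}}\to\CO_{S^\an,x_0}$ is faithfully flat, so some prime
$\fq\subset\CO_{S^\an,x_0}$ lies over $\fp$. It defines an irreducible analytic germ
at $x_0$.

\medskip

Choose an irreducible representative $Z$ of this germ that lies in the interior of
$K'$. The elements of $\fp'$ vanish on the germ, and hence on $Z$. An element of
$\Sigma$ does not belong to $\fq$, so its zero set is nowhere dense in $Z$. By
Baire's theorem, these countably many zero sets do not cover $Z$.

\qed[Proposition~\ref{p:Baire}]

\section{Comparison of the Langlands functors} \label{s:L}

In this section we show that $\RH_\sigma$ intertwines first the coarse Langlands
functors, and then the actual ones.

\ssec{The coarse functors}

\sssec{}

Let $\Poinc\in\bD$ and $\Poinc^\Betti\in\Shv(\Bun_G)$ be the vacuum Poincar\'e objects
of \cite[Sects.~1.3 and 3.3]{GR1}. The functor
$$\BL_{G,\on{coarse}}:\bD\to\QCoh(\LS_\cG)$$
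is right adjoint to the action of $\QCoh(\LS_\cG)$ on $\Poinc$. The functor
$\BL^\Betti_{G,\on{coarse}}$ is obtained in the same way from $\bi^L(\Poinc^\Betti)$.
Both functors are linear over the spectral action. By base change they give
$$\BL_\sigma:\bD_\sigma\to\Amod,\qquad\BL^\Betti_\sigma:\bB_\sigma\to\Amod.$$
These functors are corepresented by
$$\Aut_\sigma:=\ind_\sigma(\Poinc),\qquad
\Aut^\Betti_\sigma:=\ind_\sigma^\Betti(\Poinc^\Betti),$$
the Whittaker-normalized families of eigensheaves.

\begin{thm} \label{t:coarse}
There are canonical isomorphisms
$$\RH_\sigma(\Aut_\sigma)\simeq\Aut^\Betti_\sigma\qquad\text{and}\qquad
\BL^\Betti_\sigma\circ\RH_\sigma\simeq\BL_\sigma,$$
compatible with morphisms of charts.
\end{thm}

\begin{proof}

The definition of $\Poinc$ involves the exponential D-module. However, the map along
which it is pushed forward factors through the quotient by the maximal torus. After
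this averaging the D-module becomes regular holonomic, and it corresponds to the
sheaf that defines $\Poinc^\Betti$; see \cite[Sect.~3.3]{GR1}. Thus $\Poinc$ is
regular holonomic and $\DR(\Poinc)\simeq\Poinc^\Betti$.

\medskip

The first isomorphism now follows from \eqref{e:RH ind}. The second follows from the
first, since $\RH_\sigma$ is fully faithful.

\end{proof}

Together with Theorem~\ref{t:main}, this proves Theorem~\ref{t:intro}. Evaluating on
$\ind_\sigma(\CF)$ and using \eqref{e:RH ind}, we obtain:

\begin{cor} \label{c:transform}
For ind-holonomic $\CF\in\bD$ there is an isomorphism
$$\sigma^*\bigl(\BL_{G,\on{coarse}}(\CF)\bigr)\simeq
(\sigma^\Betti)^*\bigl(\BL^\Betti_{G,\on{coarse}}(\bi^L(\DR(\CF)))\bigr)$$
in $\Amod$, functorial in $\CF$ and in the chart.
\end{cor}

\begin{rem}
The D-module $\CF$ in the corollary may have irregular singularities. So its Stokes
data can affect the algebraic structure of its coarse Langlands transform, but not
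the pullback of that transform to any chart.
\end{rem}

\ssec{The ind-coherent functors}

From now on we assume that $G$ is semi-simple and that the genus of $X$ is at least
$2$, and we use GLC.

\sssec{} \label{sss:flat}

Under these assumptions, $\LS_\cG$ and $\LS_\cG^\Betti$ are classical stacks. They
are the quotients by $\cG$ of the schemes of local systems framed at a point, and
monodromy is a $\cG$-equivariant isomorphism between the analytifications of these
schemes \cite{Si}. We write $\LS_\cG^\an$ for the common analytic stack.

\medskip

We call a chart \emph{smooth} if $S\to\LS_\cG$ is smooth. Then $S^\an\to\LS_\cG^\an$
is flat. Analytic local rings are faithfully flat over the corresponding algebraic
local rings and over those of $A$. It follows that $\Spec(A)$ is flat over both
$\LS_\cG$ and $\LS^\Betti_\cG$.

\sssec{}

For a smooth chart, let $\Coh_\Nilp(A)$ and $\Coh^\Betti_\Nilp(A)$ be the thick
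subcategories of $\Amod$ generated by the pullbacks of $\Coh_\Nilp(\LS_\cG)$ and
$\Coh_\Nilp(\LS^\Betti_\cG)$, respectively.

\begin{lem} \label{l:indcoh}
The coarsening functor identifies the compact objects of
$$\IndCoh_\Nilp(\LS_\cG)\underset{\QCoh(\LS_\cG)}\otimes\Amod$$
with $\Coh_\Nilp(A)$. The same holds in the Betti setting.
\end{lem}

\begin{proof}

The category is compactly generated by the images of the objects of
$\Coh_\Nilp(\LS_\cG)$. The complex of maps between the images of $\CG_1$ and $\CG_2$
is $\Hom_{\IndCoh(\LS_\cG)}(\CG_1,\sigma_*(A)\otimes\CG_2)$.

\medskip

The sheaf $\sigma_*(A)$ is flat. Locally it is a filtered colimit of free modules,
so it acts on $\IndCoh(\LS_\cG)$ by a t-exact functor. Hence
$\sigma_*(A)\otimes\CG_2$ is bounded, and the above complex can be computed in
$\QCoh(\LS_\cG)$. There it equals $\Hom_A(\sigma^*\CG_1,\sigma^*\CG_2)$. The Betti
case is identical.

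\end{proof}

\begin{thm} \label{t:indcoh}
For a smooth chart we have $\Coh_\Nilp(A)=\Coh_\Nilp^\Betti(A)$, and the base changes
of the two Langlands functors form a commutative diagram of equivalences
$$
\begin{CD}
\bD_\sigma @>{\BL_G}>> \on{Ind}(\Coh_\Nilp(A)) \\
@V{\RH_\sigma}VV @| \\
\bB_\sigma @>{\BL^\Betti_G}>> \on{Ind}(\Coh^\Betti_\Nilp(A)).
\end{CD}
$$
\end{thm}

\begin{proof}

The horizontal arrows are equivalences by GLC and Lemma~\ref{l:indcoh}. Since the
coarsening of $\BL_G$ is $\BL_{G,\on{coarse}}$, and similarly in the Betti setting,
they are given on compact objects by $\BL_\sigma$ and $\BL_\sigma^\Betti$. The
equivalence $\RH_\sigma$ matches the compact objects. So both assertions follow from
Theorem~\ref{t:coarse}.

\end{proof}

\section{Transforms of constructible D-modules} \label{s:appl}

In this section we glue the isomorphisms of Corollary~\ref{c:transform} over
$\LS_\cG^\an$. We continue to assume that $G$ is semi-simple and that the genus is at
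least $2$.

\ssec{Two algebraic structures}

\sssec{} \label{sss:constr}

We call $\CF\in\bD$ \emph{constructible} if it lies in the thick subcategory generated
by the objects $\pi_!(\CN)$, where $\pi:Y\to\Bun_G$ is a smooth map from an affine
variety and $\CN$ is a regular holonomic D-module on $Y$. For example, each $\delta_y$
is constructible. We set
$$\CF^\Betti:=\bi^L(\DR(\CF))\in\bB.$$

\begin{thm} \label{t:bialg}
Let $\CF$ be constructible. Then $\BL_G(\CF)$ and $\BL_G^\Betti(\CF^\Betti)$ are
bounded coherent complexes. For every $j$ there is an isomorphism
$$H^j(\BL_G(\CF))^\an\simeq H^j(\BL_G^\Betti(\CF^\Betti))^\an$$
of coherent analytic sheaves on $\LS_\cG^\an$, functorial in $\CF$.
\end{thm}

\begin{proof}

By GLC, the first assertion says that $\CF$ and $\CF^\Betti$ are compact. We may assume
that $\CF=\pi_!(\CN)$. This object corepresents $\Hom(\CN,\pi^!(-))$, which preserves
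colimits. Since $\CN$ is regular, $\DR(\CF)\simeq\pi_!(\DR(\CN))$. So $\CF^\Betti$
corepresents the functor $\Hom(\DR(\CN),\pi^!(-))$ on $\bB$, which preserves colimits
by Lemma~\ref{l:stalks}.

\medskip

Let $S\to\LS_\cG$ be smooth, with $S$ affine. By Sect.~\ref{sss:flat}, the functors
$\sigma^*$ and $(\sigma^\Betti)^*$ are t-exact for every $K$. On a coherent sheaf, they
compute the sections over $K$ of the pullback of its analytification. So
Corollary~\ref{c:transform} identifies the sections over $K$ of the two sheaves in the
statement, compatibly with shrinking $K$.

\medskip

Every point of $S^\an$ has a neighborhood basis consisting of such compacts $K$. We thus
get an isomorphism over $S^\an$. These isomorphisms are compatible with maps between the
schemes $S$, so they descend to $\LS_\cG^\an$.

\end{proof}

\ssec{Consequences}

\sssec{}

Let $\LS_\cG^{\on{irred}}$ be the irreducible locus. It is smooth, so coherent complexes
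on it have Chern characters. The two algebraic structures give two mixed Hodge structures
on its cohomology.

\begin{cor} \label{c:chern}
Let $\CF$ be constructible. Then
$$\on{ch}_i(\BL_G(\CF))\in H^{2i}(\LS_\cG^{\on{irred},\an},\BQ)$$
is an algebraic class for the Betti algebraic structure as well. In particular, it lies
in $W_{2i}$ for the Betti weight filtration.
\end{cor}

\begin{proof}

The topological Chern character of a coherent sheaf on a smooth variety depends only on
its analytification \cite{AH}. The same holds equivariantly, as one sees from
finite-dimensional approximations to the Borel construction. So by
Theorem~\ref{t:bialg}, the class in question equals
$\on{ch}_i(\BL_G^\Betti(\CF^\Betti))$.

\end{proof}

\begin{rem}
For an abelian variety, the Betti moduli space of rank one local systems is a torus,
and $W_{2i}H^{2i}=0$ for $i>0$. So Corollary~\ref{c:chern} is the non-abelian counterpart
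of the vanishing of the rational Chern classes of Fourier--Mukai transforms of holonomic
D-modules; cf.\ \cite{Sch}.
\end{rem}

\sssec{}

Recall that a $G$-bundle is \emph{very stable} if it has no non-zero nilpotent Higgs
field. Since $\Nilp$ is Lagrangian \cite[Sect.~2.10]{BD1}, such bundles form a dense open
substack of $\Bun_G$.

\begin{cor} \label{c:Serre}
Let $y$ and $z$ be non-isomorphic very stable bundles in the same connected component of
$\Bun_G$. Then $\BL_G(\delta_y)$ and $\BL_G(\delta_z)$ are not isomorphic, but
$$H^j(\BL_G(\delta_y))^\an\simeq H^j(\BL_G(\delta_z))^\an\quad\text{for all }j.$$
\end{cor}

\begin{proof}

The $*$-fiber of $\delta_y$ is non-zero at $y$ and zero at $z$. So
$\delta_y\not\simeq\delta_z$, and the first assertion follows from GLC.

\medskip

The objects of $\bB$ are locally constant on the very stable locus, and $y$ can be joined
to $z$ by a path in this locus. Such a path identifies the functors $i_y^!$ and $i_z^!$ on
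$\bB$. Hence $\bi^L(\delta_y)\simeq\bi^L(\delta_z)$, and the second assertion follows from
Theorem~\ref{t:bialg}.

\end{proof}

\end{document}
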